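\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{conj}[thm]{Conjecture}
\setenumerate[0]{label=(\roman*), ref=\roman*}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}

\begin{document}
\title{A quadruple exponential bound for the disjoint unions theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that if $n\ge \exp\exp(r^{2^{Ck^3}})$, then, for any $r$-coloring of the subset sums of $n$ positive integers, there are $k$ disjoint non-empty subsets whose sums generate a monochromatic set of subset sums. This replaces the tower of height linear in $rk$ in Taylor's 1981 bound for the disjoint unions theorem by a tower of height four. The same method shows that, for $3\le k\le p$, a subset of $\mathbb{F}_p^n$ with no non-trivial $k$-term progression whose difference lies in $\{0,1\}^n$ has density at most $p(\log\log n)^{-c_k}$.
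\end{abstract}

\section{Introduction}

For a set $A$ of positive integers, let $\Sigma(A)$ be the set of sums of its finite non-empty subsets. Ramsey theory asks two kinds of question about these sets. In the first, one colors the summands and asks how large $\Sigma(A_i)$ must be for some color class $A_i$. An example is the problem of Erd\H{o}s on logarithmic density solved by Conlon, Fox and Pham~\cite{CFP}. In the second, one colors the sums and looks for a monochromatic set of subset sums. Folkman's theorem says that every $r$-coloring of a long enough interval $[n]$ contains a monochromatic $\Sigma(B)$ with $|B|=k$.

The disjoint unions theorem of Graham and Rothschild~\cite{GR} says that such a structure can be found inside $\Sigma(A)$ for \emph{every} sufficiently large set $A$. Let $U(k,r)$ be the least $n$ such that, whenever the non-empty subsets of $[n]$ are $r$-colored, there are disjoint non-empty sets $S_1,\dots,S_k$ all of whose non-empty unions have the same color. Equivalently, whenever $|A|\ge U(k,r)$ and $\Sigma(A)$ is $r$-colored, $A$ has $k$ disjoint non-empty subsets whose sums generate a monochromatic set of subset sums.

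In 1981, Taylor~\cite{Ta} bounded $U(k,r)$ by a tower of height $O(rk)$. To our knowledge, no tower of bounded height has been obtained since, either for $r=2$ or for any fixed $k\ge3$. For Folkman's theorem with $k$ fixed, Sanders~\cite{Sa} proved a bound which is doubly exponential in $r$. His proof uses Gowers' local inverse theorem~\cite{Go}, which depends on the group structure of the integers. We prove a local inverse theorem for set systems and deduce the following result.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that, for all $k,r\ge2$,
\[
U(k,r)\le \exp\exp\big(r^{2^{Ck^3}}\big).
\]
\end{thm}

At least two of the four exponentials in $k$ are necessary. Indeed, for $k\ge4$ and $n=\lfloor 2^{2^{k-1}/k}\rfloor$, Balogh, Eberhard, Narayanan, Treglown and Wagner~\cite{BENTW} found a two-coloring of $[n]$ in which $x$ and $2x$ always have different colors and no $\Sigma(B)$ with $|B|=k$ is monochromatic. Giving each subset of $[n]$ the color of its size shows that $U(k,2)>n$.

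The inverse theorem also has a density application. Furstenberg and Katznelson~\cite{FK} showed that dense subsets of $\mathbb F_p^n$ contain progressions whose difference is a subset sum of the standard basis. For three-term progressions, Bhangale, Khot, Liu and Minzer~\cite{BKLM}, following~\cite{BKM}, showed that density of order $(\log\log\log n)^{-c}$ suffices. We improve this and extend it to all lengths. For four or more terms, we know of no earlier bound with a bounded number of logarithms.

\begin{thm}\label{thm:ap}
There is an absolute constant $C$ such that the following holds. Let $p$ be prime, $3\le k\le p$ and $0<\alpha\le1$. If $n\ge\exp\exp((p/\alpha)^{2^{Ck^3}})$, then every subset of $\mathbb F_p^n$ of density at least $\alpha$ contains a progression $x,x+d,\dots,x+(k-1)d$ with $d\in\{0,1\}^n\setminus\{0\}$.
\end{thm}

We state the inverse theorem in Section~\ref{sec:frames} and prove it in Sections~\ref{sec:poly}--\ref{sec:inverse}. As in Gowers' work, the derivatives of a non-uniform function correlate with characters, and the task is to make these characters trivial. In place of Freiman's theorem, we use an exchangeability argument. This reduces the problem to one about polynomials, which we solve with a polynomial Ramsey theorem for weighted hypergraphs.

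\section{Frames}\label{sec:frames}

Throughout, $C$ denotes a sufficiently large absolute constant, which may change between statements, and implied constants are absolute. We write $\T=\mathbb R/\mathbb Z$ and $e(\theta)=e^{2\pi i\theta}$. For $\theta\in\T^R$, we let $\|\theta\|$ be the largest distance of a coordinate from $0$.

Let $\Gamma$ be a finite alphabet. A \emph{configuration} on $[n]$ is a multiset of \emph{atoms} $(i,\sigma)\in[n]\times\Gamma$. It is \emph{simple} if it has at most one atom for each $i$. We write $x\sim L$, and say that $x$ has \emph{scale} $L$, if the multiplicities of the atoms in $x$ are independent Poisson variables with mean $L/n$. Variables introduced in this way are independent. Scales add when independent configurations are added, and $x\sim L$ fails to be simple with probability at most $(|\Gamma|L)^2/n$. We always assume that $n\ge L^4$.

A \emph{frame} $\F$ of scale $\ell$ consists of a configuration $x_0$, its \emph{base}, and disjoint non-empty \emph{blocks} $B_1,\dots,B_m\subseteq[n]$ with $m\ge\ell^4$. It sends a configuration $z$ on $[m]$ to
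\[
\F(z)=x_0+\sum_{i,\sigma}z_{i,\sigma}\,(B_i\times\{\sigma\}).
\]
A \emph{random point} of $\F$ is $\F(z)$ with $z\sim\ell$. A \emph{refinement of $x\sim L$ to scale $\ell$} is a random frame of scale $\ell$ whose random point is within total variation distance $1/\ell$ of $x$. We use three operations freely.
\begin{enumerate}
\item A frame can be \emph{restricted} to scale $\ell'\le\ell$ by replacing its base with $\F(z')$, where $z'\sim\ell-\ell'$. This preserves the joint distribution of the blocks and the random point. Restricting the frame with empty base and singleton blocks gives the \emph{trivial} refinement.
\item If we refine to scale $\ell_1$ and then refine within each frame to scale $\ell_2\le\ell_1$, the composition, restricted to scale $\ell_2/2$, is a refinement.
\item An $N$-tuple of configurations is a configuration over $\Gamma\times[N]$. A refinement of it to scale $\ell$ uses the same blocks for all components, and these components are independent given the frame. After restricting to scale at most $\ell/N$, we may add components to obtain a refinement of their sum.
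\end{enumerate}

For a function $f$ on configurations, define the cut norm
\[
\|f\|_{s,L}=\sup\Big|\E f(u_1+\dots+u_s)\prod_{i=1}^sg_i(u_1,\dots,u_s)\Big|,
\]
where $u_i\sim L/s$ and $g_i$ ranges over complex functions with $|g_i|\le1$ which do not depend on $u_i$. The following local inverse theorem is our main tool.

\begin{thm}\label{thm:inv}
Let $0<\epsilon\le1/2$ and $|\Gamma|\le1/\epsilon$, and set $\delta=\epsilon^{2^{Cs^2}}$ and $M=\lceil\exp(\epsilon^{-2^{Cs^3}})\rceil$. Suppose that $\ell\ge2$, $L\ge\ell^M$ and $f$ takes values in $[-1,1]$ with $\|f\|_{s,L}\ge\epsilon$. Then there is a refinement $\F$ of $x\sim L$ to scale $\ell$ with
\[
\E_{\F}\big|\E_{z\sim\ell}f(\F(z))\big|\ge\delta.
\]
\end{thm}

Here and in the lemmas below, the conclusion survives restriction. We may therefore replace $\ell$ by $\ell^A\ge 2^A$ at the cost of multiplying $M$ by $A$. This allows us to assume that $\ell$ is large compared with the other parameters and to ignore the factor two in (ii).

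We use the standard \emph{box inequality}, proved by $s$ applications of Cauchy--Schwarz. For independent $u_i$, any bounded $F(u_1,\dots,u_s)$ and $g_i$ as above, it says that
\[
\Big|\E F\prod_ig_i\Big|^{2^s}\le\E\prod_{\omega\in\{0,1\}^s}F(u_1^{\omega_1},\dots,u_s^{\omega_s}),
\]
where $u_i^0,u_i^1$ are independent copies of $u_i$ and factors with $|\omega|$ odd are conjugated. Conversely, if $|F|\le1$, the right-hand side is at most the cut norm of $F$.

Non-trivial refinements come from the next lemma, a relative of the restriction lemmas used for the density Hales--Jewett theorem~\cite{Po}.

\begin{lem}\label{lem:shift}
Let $x\sim L$ and let $J$ be a uniformly random $m$-subset of $[n]$, where $m\le\sqrt L$. Let $Y$ be a simple configuration supported on $J$, depending arbitrarily on $J$, with $(J,Y)$ independent of $x$. Then $x+Y$ is within total variation distance $m/\sqrt L$ of $x$.
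\end{lem}

\begin{proof}
Put $\lambda=L/n$. For fixed $Y$, the density of $x+Y$ relative to $x$ is $R_Y=\prod_{g\in Y}x_g/\lambda$, and $\E R_YR_{Y'}=(1+1/\lambda)^{|Y\cap Y'|}$. If $J'$ is an independent copy of $J$, the averaged density therefore has second moment at most
\[
\E(1+1/\lambda)^{|J\cap J'|}\le\sum_{j}\binom mj\Big(\frac{m}{n\lambda}\Big)^j\le e^{m^2/L}\le1+\frac{2m^2}L.
\]
The lemma follows from Cauchy--Schwarz.
\end{proof}

Taking the worst $Y$ for each $J$, we see that every event $E$ satisfies
\begin{equation}\label{eq:all}
\E_J\max_Y\PP(x+Y\in E)\le\PP(x\in E)+m/\sqrt L.
\end{equation}

\section{Polynomials on frames}\label{sec:poly}

Call a function $\phi$ from configurations to $\T^R$ a \emph{$(d,\epsilon)$-polynomial at scale $L$} if, for $u_j^0,u_j^1\sim L/(d+1)$ with $0\le j\le d$, the test
\begin{equation}\label{eq:test}
\Big\|\sum_{\omega\in\{0,1\}^{d+1}}(-1)^{|\omega|}\phi(u_0^{\omega_0}+\dots+u_d^{\omega_d})\Big\|\le\frac1L
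\end{equation}
fails with probability at most $\epsilon$. In this section, we show that such functions can be made almost constant.

\begin{lem}\label{lem:poly}
Let $\phi$ be a $(d,\epsilon)$-polynomial at scale $L\ge\ell^M$, where $\ell\ge2$ and $M=\exp(C^d|\Gamma|^dR)$. Then there are a refinement $\F$ to scale $\ell$ and constants $\theta_\F\in\T^R$ such that
\[
\PP_{\F,z}\big(\|\phi(\F(z))-\theta_\F\|>1/\ell\big)\le2^{O(d^2)}\epsilon+1/\ell.
\]
\end{lem}

We need three known results.
\begin{enumerate}
\item (Erd\H{o}s and Rado~\cite{ER}.) Any family of more than $m!(m-1)^m$ sets of size $m$ contains a sunflower with $m$ petals.
\item (Kuperberg, Lovett and Peled~\cite{KLP}.) For $2\le d\le m$, there is a non-empty set $\Pi$ of $m^{O(d)}$ permutations of $[m]$ such that a uniformly random member of $\Pi$ sends each $d$-tuple of distinct elements to a uniformly random such tuple.
\item (Weyl's theorem, in the explicit form of~\cite[Section 5]{Go}.) For $\theta\in\T$, $d\ge1$ and $m\ge2$, there is a positive integer $q\le m^{2^{O(d^2)}}$ with $\|q^d\theta\|\le1/m$.
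\end{enumerate}

For a function $T$ on $[n]^d$, write $T(B_1,\dots,B_d)$ for its sum over $B_1\times\dots\times B_d$. We say that $T$ is \emph{constant on} a family of disjoint blocks if this sum is the same for all $d$-tuples of distinct blocks. For singleton blocks, finding such a family is the hypergraph Ramsey problem. For larger blocks, a polynomial bound holds. The first step of the proof is modeled on Brauer's diagonalization of forms~\cite{Br}.

\begin{lem}\label{lem:ramsey}
For $d\ge1$, there is $M_d\le\exp(O(2^d))$ with the following property. Let $m\ge2$, $n\ge m^{M_d}$ and let $Z$ be an abelian group of order at most $2^m$. Given $T_j:[n]^j\to Z$ for $1\le j\le d$, there are $m$ disjoint non-empty blocks of equal size on which every $T_j$ is constant.
\end{lem}

\begin{proof}
For $d=1$, take $M_1=4$. At least $2^{-m}\binom nm\ge m^{2m}$ of the $m$-subsets of $[n]$ have the same sum. Find a sunflower among them and delete its kernel.

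Let $d\ge2$ and $m_1=\lceil((d+1)m)^{M_{d-1}}\rceil$. It is enough to find $m_1$ disjoint blocks of equal size such that, for distinct $i_1,\dots,i_d$,
\begin{equation}\label{eq:lower}
T_d(B_{i_1},\dots,B_{i_d})=\sum_{j=1}^dA_j(i_1,\dots,i_{j-1},i_{j+1},\dots,i_d)
\end{equation}
for some functions $A_j$. Indeed, the induction hypothesis for the group $Z^{d+1}$ then gives $m$ disjoint unions of equally many of these blocks on which $A_1,\dots,A_d,T_1,\dots,T_{d-1}$ are constant. By \eqref{eq:lower}, so is $T_d$.

Let $\Pi$ be the set of permutations of $[m_1]$ from (ii), and put $W=(|\Pi|mm_1^d)^4$. For $g=1,\dots,W$ in turn, choose blocks $B_1^g,\dots,B_{m_1}^g$ of equal size from a fresh part of $[n]$, as follows. Consider all functions of between $1$ and $d-1$ variables obtained by substituting earlier blocks into the other arguments of $T_d$. There are $m_1^{O(d^2)}$ of them. By induction, applied to a power of $Z$, we can make them all constant on the new blocks, using $m_1^{O(d^2)M_{d-1}}$ elements.

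Let $T^g\in Z^{[m_1]^d}$ be the array of values of $T_d$ on the $g$th family. By the case $d=1$, there are disjoint non-empty sets $G_\pi\subseteq[W]$, for $\pi\in\Pi$, such that $\sum_{g\in G_\pi}T^g$ is the same array $T^*$ for every $\pi$. Set
\[
B_i=\bigcup_{\pi\in\Pi}\ \bigcup_{g\in G_\pi}B^g_{\pi(i)}
\]
and expand $T_d(B_{i_1},\dots,B_{i_d})$. The terms involving a single family add up to $\sum_\pi T^*(\pi(i_1),\dots,\pi(i_d))$, which is constant by the choice of $\Pi$. In any other term, the latest family occupies between $1$ and $d-1$ positions, and the term does not depend on the indices in those positions. This proves \eqref{eq:lower}, with $M_d\le d^{O(1)}M_{d-1}^2$.
\end{proof}

\begin{lem}\label{lem:weyl}
Let $d\ge1$, $T:[n]^d\to\T^R$, $m\ge2$ and $n\ge m^M$, where $M=\lceil\exp(C^dR)\rceil$. Then there are $m$ disjoint non-empty blocks with $\|T(B_{i_1},\dots,B_{i_d})\|\le1/m$ for all distinct $i_1,\dots,i_d$.
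\end{lem}

\begin{proof}
For each $\theta\in\T^R$, there is $q\le Q:=m^{2^{O(d^2R)}}$ with $\|q^d\theta\|\le1/(2m)$. To see this, apply (iii) to one coordinate at a time, each time with enough precision to absorb the later multipliers.

We may take $n=m^M$. Round the values of $T$ to multiples of $1/(mn^d)$, which changes any block sum by at most $1/(2m)$. The rounded values lie in a group of order at most $2^{R(dM+1)m}$. By Lemma~\ref{lem:ramsey}, there are $mQ$ blocks on which the rounded function has a constant value $\theta$. Group these blocks $q$ at a time.
\end{proof}

We now combine this with a self-correction argument of the kind introduced in~\cite{BLR}.

\begin{proof}[Proof of Lemma~\ref{lem:poly}]
For $d=0$, fix a suitable value of $u_0^1$ and take the trivial refinement. For $d\ge1$ and large $\ell$, we find a refinement to scale $\ell$ such that $\phi\circ\F$ is a $(d-1,\epsilon_\F)$-polynomial at scale $\ell$, with $\E\epsilon_\F\le2^{O(d)}(\epsilon+1/\ell)$. Iterating this $d$ times proves the lemma.

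Let $m'=\lceil\ell^{2d+4}\rceil$ and let $m$ be the number of elements needed to obtain $m'$ blocks from Lemma~\ref{lem:weyl} for the torus $\T^{R|\Gamma|^d}$. We only require that $L\ge m^{d+4}$. Choose a random $m$-set $J$. Consider adding configurations supported on $J$, with simple sum, to the $2d+2$ variables in \eqref{eq:test}, and let $\epsilon_J$ be the largest resulting failure probability. By \eqref{eq:all}, $\E\epsilon_J\le\epsilon+1/\ell$.

Write $\Delta_Y\phi(x)=\phi(x+Y)-\phi(x)$. Let $Y_0,\dots,Y_d$ be supported on $J$ with simple sum and put $\Delta=\Delta_{Y_1}\cdots\Delta_{Y_d}$. Take the alternating sum of the $2^d$ tests in which $Y_0$ is added to $u_0^1$ and, for each $j\ge1$, either $Y_j$ or nothing is added to $u_j^1$. With $v=u_1^1+\dots+u_d^1$, this gives
\[
\PP\big(\|\Delta\phi(u_0^1+v+Y_0)-\Delta\phi(u_0^0+v)\|>2^d/L\big)\le2^d\epsilon_J.
\]
Resample the $d+1$ summands one at a time, taking $Y_0=0$ except at the last step. With $A=(d+1)2^d$ and $x,x'\sim L$, we find that $\|\Delta\phi(x+Y_0)-\Delta\phi(x')\|\le A/L$ with probability at least $1-A\epsilon_J$. Using the case $Y_0=0$ to fix a typical value of $\Delta\phi(x')$, we obtain $T(Y_1,\dots,Y_d)\in\T^R$, not depending on $Y_0$, such that
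\begin{equation}\label{eq:T}
\PP\big(\|\Delta\phi(x+Y_0)-T(Y_1,\dots,Y_d)\|>2A/L\big)\le2A\epsilon_J.
\end{equation}

Suppose that $6A\epsilon_J<1$. Since $\Delta_{Y+Y'}\phi(x)=\Delta_Y\phi(x)+\Delta_{Y'}\phi(x+Y)$, three applications of \eqref{eq:T} show that $T$ is additive in each argument up to an error of $6A/L$. Hence $T(Y_1,\dots,Y_d)$ is within $6Am^d/L$ of the sum of $T(g_1,\dots,g_d)$ over atoms $g_j\in Y_j$. Apply Lemma~\ref{lem:weyl} to the function which sends distinct $i_1,\dots,i_d\in J$ to
\[
\big(T((i_1,\sigma_1),\dots,(i_d,\sigma_d))\big)_{\sigma\in\Gamma^d}
\]
and is zero elsewhere. This gives $m'$ blocks in $J$. If $6A\epsilon_J\ge1$, choose them arbitrarily.

Let $\F$ have these blocks and an independent base $x\sim L$. By Lemma~\ref{lem:shift}, it is a refinement to scale $\ell$, since $m/\sqrt L+(|\Gamma|\ell)^2/m'\le1/\ell$. With probability at least $1-1/\ell$, the $2d$ variables in the test of degree $d-1$ for $\phi\circ\F$ have a simple sum with at most $\ell^2$ atoms. If $V_j^0,V_j^1$ are the corresponding configurations on $J$, the tested expression equals
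\[
\sum_{\omega\in\{0,1\}^d}(-1)^{|\omega|}\Delta_{V_1^{\omega_1}}\cdots\Delta_{V_d^{\omega_d}}\phi(x).
\]
By \eqref{eq:T}, outside a further event of probability $2^d\cdot6A\epsilon_J$, this has norm at most $2^d(\ell^{2d}/m'+8Am^d/L)\le1/\ell$, as required.
\end{proof}

\section{Correlation with characters}\label{sec:char}

A \emph{character} is an element $\xi\in\T^{[n]\times\Gamma}$, acting on configurations by $\xi\cdot t=\sum_g\xi_gt_g$. The quantity
\[
|\xi|=\Big(\frac1{2n}\sum_g|1-e(\xi_g)|^2\Big)^{1/2}
\]
satisfies the triangle inequality. For a frame $\F$, put $(\F^*\xi)_{i,\sigma}=\sum_{j\in B_i}\xi_{j,\sigma}$. If $\F$ has scale $\ell$, direct calculation gives
\begin{equation}\label{eq:char}
\big|\E_{z\sim\ell}\,e(\xi\cdot\F(z))\big|=\exp(-\ell|\F^*\xi|^2)\qquad\text{and}\qquad\E_{t\sim L}\|\xi\cdot t\|\le|\Gamma|L|\xi|.
\end{equation}

The next lemma is an analogue of the inverse theorem for the swap norm in~\cite{BKLM}. The separation of scales allows a short proof, using ideas from quantum de Finetti theorems (see~\cite{BKS,CKMR}).

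\begin{lem}\label{lem:char}
Let $0<\epsilon\le1$, let $\Lambda\ge(C|\Gamma|/\epsilon)^2$ be an integer and let $t\sim\Lambda$ and $x\sim L$ with $L\ge\Lambda^{40}$. If $g$ and $u$ take values in $[-1,1]$ and $\E_x|\E_tg(x+t)u(t)|^2\ge\epsilon^2$, then $|\E u(t)e(-\xi\cdot t)|\ge\epsilon^2/200$ for some character $\xi$.
\end{lem}

\begin{proof}
Let $q=\Lambda^3$ and call a configuration of scale $\Lambda^{-2}$ a \emph{slot}. Then $t$ is a sum of $q$ slots. After fixing part of $x$, we may assume that $x$ is a sum of $q^{13}$ slots. Let $H$ be the complex $L^2$-space of a slot, so that $u\in H^{\otimes q}$ and $g\in H^{\otimes(q^{13}+q)}$ are symmetric tensors of norm at most $1$. Rescale $g$ to have norm $1$. For $v\in H^{\otimes j}$, let $N(v)$ be the norm of the partial inner product of $g$ with $v$ along $j$ slots. This is a seminorm and $N(u)\ge\epsilon$.

We first pass to a space of low dimension. View $u$ as an element of $H\otimes H^{\otimes(q-1)}$, and let $W\subseteq H$ be spanned by the singular vectors with singular value above $q^{-4}$. Then $\dim W\le q^8$. If $\Pi$ is the projection onto $W$, we have $u=u'+u_1+\dots+u_q$, where
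\[
u'=\Pi^{\otimes q}u,\qquad u_i=\big(\Pi^{\otimes(i-1)}\otimes(1-\Pi)\otimes1^{\otimes(q-i)}\big)u.
\]
The singular values of $u_i$ between its $i$th factor and the rest are at most $q^{-4}$. Fix $q-1$ slots. For each other slot $j$, let $Q_j$ be the operator $u_iu_i^*$ acting on the fixed slots and slot $j$, with slot $j$ as the $i$th factor. The singular value decomposition gives $\|Q_jQ_{j'}\|\le q^{-8}$ for $j\ne j'$. By the symmetry of $g$,
\[
N(u_i)^4=\langle g,\E_jQ_jg\rangle^2\le\big\|(\E_jQ_j)^2\big\|\le q^{-8}+q^{-13}.
\]
Hence $N(u')\ge\epsilon-2/q\ge\epsilon/2$.

Next, let $v=u'/\|u'\|$, $m=q^9$ and $R=q^{12}$. The projections onto $v$ on $R$ disjoint sets of $q$ slots commute. Under the joint spectral measure of $g$, they are $R$ exchangeable events, each of probability $N(v)^2\ge\epsilon^2/4$. If $S$ is the number which occur, then Jensen's inequality gives
\[
N(v^{\otimes m})^2=\E\binom Sm\Big/\binom Rm\ge\E\Big(\frac{(S-m)_+}R\Big)^m\ge\big(N(v)^2/2\big)^m.
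\]
As $g$ is symmetric, the symmetrization of $u'^{\otimes m}$ therefore has squared norm at least $(\epsilon^2/8)^m$. The space of symmetric tensors in $W^{\otimes qm}$ has dimension $D\le(qm+1)^{q^8}\le2^m$. By Schur's lemma, the projection onto it is $D$ times the average of the projections onto $z^{\otimes qm}$ over unit vectors $z\in W$. Thus some such $z$ satisfies
\[
|\langle u,z^{\otimes q}\rangle|=|\langle u',z^{\otimes q}\rangle|\ge\epsilon/4.
\]

Perturb $z$ to a unit vector in $H$ which never vanishes, keeping a correlation of $\epsilon/5$. Put $Z=z^{\otimes q}$ and $A=10/\epsilon$. The function
\[
\min(|Z|,A^2/|Z|)=A\int_{\mathbb R}(|Z|/A)^{i\theta}\frac{d\theta}{\pi(1+\theta^2)}
\]
is within $1/A$ of $|Z|$ in $L^1$. So, for some $\theta$, the function $u$ has correlation at least $\epsilon^2/100$ with $w^{\otimes q}$, where $w=z|z|^{i\theta-1}$ has modulus one. Outside an event of probability $|\Gamma|^2/\Lambda$, each slot of $t$ contains at most one atom. In that case, $w^{\otimes q}=w(0)^qe(\xi\cdot t)$, where $e(\xi_a)=w(a)/w(0)$ for each atom $a$.
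\end{proof}

\section{Eliminating characters}\label{sec:spectral}

Fix $0<\gamma\le1$ and a scale $\Lambda$. A character-valued partial function $\xi(h_1,\dots,h_s)$ of $s$ configurations is \emph{spectral} if there are functions $f_\omega$ with values in $[-1,1]$ such that, whenever $\xi(h)$ is defined,
\[
\Big|\E_{t\sim\Lambda}\,e(-\xi(h)\cdot t)\prod_{\omega\in\{0,1\}^s}f_\omega(t+\omega_1h_1+\dots+\omega_sh_s)\Big|\ge\gamma.
\]
This property is preserved if we translate an argument, fix an argument or add a dummy argument. The key lemma says that spectral maps can be made trivial on a refinement.

\begin{lem}\label{lem:key}
Let $s\ge0$, $P\ge\max(2,|\Gamma|,1/\gamma)$ and $x_1,\dots,x_N\sim L$ with $1\le N\le P$. Consider at most $P$ spectral maps, each evaluated at no more than $s$ arguments, where the arguments of a map are sums of disjoint non-empty subfamilies of $x_1,\dots,x_N$. Suppose that $\ell\ge2$ and $\ell^M\le L\le\Lambda^{1/20}$, where $M=\exp(P^{2^{C(s+1)^3}})$. Then there is a refinement $\F$ of $(x_1,\dots,x_N)$ to scale $\ell$ such that, with probability at least $1-1/P$, every value $\xi$ taken by these maps at the random point satisfies $|\F^*\xi|\le\ell^{-1/2}$.
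\end{lem}

We use the definition of a spectral map only through the following version of Gowers' additive quadruples argument~\cite{Go}.

\begin{lem}\label{lem:split}
Let $\xi$ be spectral, let $a$ and $b$ have scales at most $\Lambda^{1/10}$ and let the remaining arguments $h'$ be random and independent of $(a,b)$. Suppose that $0<\epsilon\le 1$ and $\Lambda\ge(2|\Gamma|/(\epsilon\gamma))^C$. Then there are at most $2(\epsilon\gamma)^{-4}$ fixed pairs $(a',b')$ such that, outside an event of probability $\epsilon$, if $\xi(a+b,h')$ is defined, then for one of these pairs
\[
\zeta=\xi(a+b,h')-\xi(a+b',h')-\xi(a'+b,h')+\xi(a'+b',h')
\]
is defined and satisfies $|\zeta|\le\Lambda^{-2/5}$.
\end{lem}

\begin{proof}
Choose the pairs greedily. Let $E$ be the set of $(a,b,h')$ where $\xi$ is defined but no pair chosen so far works, and suppose that $\PP(E)>\epsilon$. Put $v=t+b$. There are functions $|g_0|,|g_1|\le1$ and $|u|\le1_E$ with
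\[
\E\,u(a,b,h')\,e(-\xi(a+b,h')\cdot v)\,g_0(v-b,h')\,g_1(v+a,h')\ge\epsilon\gamma.
\]
Given $(v,h')$, the variables $a$ and $b$ are independent. Apply the box inequality to them, with conditionally independent copies $a'$ and $b'$.

If $b$ has scale $L_b$, then $b$ and $b'$ are obtained from $v$ by independently keeping each element with probability $L_b/(\Lambda+L_b)$. The four parts of $v$ determined by these choices are independent Poisson configurations. The part kept in neither has scale at least $\Lambda/2$. Averaging over it bounds $e(-\zeta\cdot v)$ by $\exp(-\Lambda|\zeta|^2/2)$. Hence, if $E^*$ is the event that all four corners lie in $E$,
\[
\E\,1_{E^*}\exp(-\Lambda|\zeta|^2/2)\ge(\epsilon\gamma)^4.
\]
The part kept in both has scale at most $L_b^2/\Lambda$, so $(b,b')$ is within total variation distance $3|\Gamma|\Lambda^{-4/5}$ of an independent pair. For independent $a,a',b,b'$, it follows that $E^*$ holds with $|\zeta|\le\Lambda^{-2/5}$ with probability at least $(\epsilon\gamma)^4/2$. Some choice of $(a',b')$ therefore reduces $\PP(E)$ by this amount.
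\end{proof}

A spectral map may switch unpredictably between several multilinear maps. We separate them by looking at a large fixed part of the input, a device familiar from direct product testing~\cite{IKW}.

\begin{proof}[Proof of Lemma~\ref{lem:key}]
We use induction on $s$. If $s=0$, the characters $\xi_i$ are constants, and $(\xi_i\cdot x_1)_i$ is a $(1,0)$-polynomial. By Lemma~\ref{lem:poly} and Markov's inequality, with probability at least $1-10/\ell$ the mean of every $e(\xi_i\cdot x_1)$ on the frame has modulus above $1/e$. The result follows from \eqref{eq:char}.

Let $s\ge1$. By adding $s$ dummy variables, we may assume that each map has exactly $s$ arguments. Call a quantity \emph{moderate} if it is at most $P^{2^{O(s^2)}}$. By the choice of $M$, we may assume that $\ell$ and all the other scales below exceed every moderate quantity that occurs. Put $L_1=L^{1/10}$ and split each variable into independent parts as
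\[
x_j=a_j+y_j+b_j,\qquad b_j=b_j^0+\dots+b_j^{s+1},
\]
where $b_j^l\sim L_1$, $y_j\sim L/2$ and $a_j$ has the remaining scale.

For now, consider one map $\xi=\xi(h_1,\dots,h_s)$. Its arguments split in the same way. We reuse the letters and write $h=a+y+b$ and $b=b^0+\dots+b^{s+1}$ for the resulting $s$-tuples. A \emph{small piece} is a tuple $(b_1^{l_1},\dots,b_s^{l_s})$, and a \emph{piece} is either a small piece or $b$.

Write $\xi\approx\xi'$ if $|\xi-\xi'|$ is at most a moderate multiple of $\Lambda^{-2/5}$. In particular, this implies $|\xi-\xi'|\le\Lambda^{-1/3}$. A \emph{list} is a collection of moderately many character-valued partial functions. When we say that a random character is taken from a list, the member used may depend on the outcome. For an $s$-tuple $c$ of independent configurations, we use the following terms.
\begin{itemize}
\item A \emph{spectral list in $c$} is a list of signed sums of at most $2^{O(s^2)}$ spectral maps, its \emph{constituents}, each evaluated at some of $c_1,\dots,c_s$. It is \emph{degenerate} if every constituent has fewer than $s$ arguments.
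\item A random character has \emph{lower order in $c$} if it is $\approx v_1+\dots+v_s$, where $v_i$ is taken from a given list of functions of $(c_j)_{j\ne i}$ and of variables independent of $c$.
\end{itemize}
In the next three claims, $1/\epsilon$ is any moderate quantity. The claims will be nested only an absolutely bounded number of times, so all sizes remain moderate.

\begin{claim}\label{cl:A}
Let $c=c^0+\dots+c^m$, with $m\le s+1$, be a sum of independent tuples of total scale at most $PL$ in each argument. Outside an event of probability $\epsilon$, each defined member of a given spectral list in $c$ is $\approx\sum_{l\in\{0,\dots,m\}^s}u_l$, where $u_l$ is taken from a spectral list in $(c_1^{l_1},\dots,c_s^{l_s})$.
\end{claim}

\begin{proof}
Split off one summand of one argument at a time, applying Lemma~\ref{lem:split} to each constituent involving it. There are at most $s(s+1)$ rounds. Each at most triples the number of terms, and replaces $Q$ constituents by at most $(2sQ/(\epsilon\gamma))^{O(1)}$.
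\end{proof}

\begin{claim}\label{cl:B}
Given a spectral list $U$ in $c$ and lists defining lower order in $c$, there is a degenerate list $U^*$ in $c$ such that, outside an event of probability $\epsilon$, each member of $U$ which has lower order in $c$ is $\approx$ a member of $U^*$.
\end{claim}

\begin{proof}
Build $U^*$ greedily. Suppose that the conclusion fails with probability above $\epsilon$. Then we can fix $u\in U$, the functions $v_i$ and the variables independent of $c$ so that $u(c)\approx\sum_iv_i$, with $u(c)$ not yet covered, on a set $E$ of probability $\epsilon'$, where $1/\epsilon'$ is moderate. Let $c'$ be an independent copy of $c$. By the box inequality, all corners of the box spanned by $c$ and $c'$ lie in $E$ with probability at least $\epsilon'^{2^s}$. The alternating sum of each $v_i$ over a box vanishes, so in this case
\[
u(c)\approx\sum_{\emptyset\ne I\subseteq[s]}(-1)^{|I|+1}u(c'_I,c_{[s]\setminus I}).
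\]
Fix a suitable $c'$ and add the right-hand side to $U^*$. Each $u$ is chosen at most $\epsilon'^{-2^s}$ times.
\end{proof}

\begin{claim}\label{cl:C}
Let $c$ be a piece, let $w$ be independent of $(a,c)$ and let $\zeta$ be a partial function of $(a+c,w)$. Given lists of functions of $(a,c,w)$ defining lower order in $a$, there are lists defining lower order in $c$ such that, outside an event of probability $\epsilon$, if $\zeta$ has lower order in $a$, then it has lower order in $c$.
\end{claim}

\begin{proof}
Let $R=\lceil1/\epsilon\rceil$ and $c^{(0)}=c$. The scale of $a$ is large enough to write $a=a^*+c^{(1)}+\dots+c^{(R)}$, with independent summands and each $c^{(j)}$ distributed as $c$. Let $E_j$ be the event that $\zeta$ has a representation from the given lists evaluated at $(a+c-c^{(j)},c^{(j)},w)$. These $R+1$ events are exchangeable, so the probability that $E_0$ is the only one to occur is at most $1/(R+1)$. For $j\ge1$, the $i$th term of the representation in $E_j$ does not depend on $c_i$. Thus $E_j$ shows that $\zeta$ has lower order in $c$.
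\end{proof}

\medskip\noindent\emph{Labels.} Apply Claim~\ref{cl:A} to $h=a+(y+b)$. We obtain partial functions $u_1(a),\dots,u_K(a)$, with $K$ moderate, such that the following holds outside an event of probability $1/(100P^2)$: if $\xi$ is defined, then $\xi-u_\lambda(a)$ has lower order in $a$ for some $\lambda$. The least such $\lambda$, when there is one, is the \emph{label}. It is a function of $(a,y+b)$. We use the same $K$ for all our maps, and only now set $\epsilon=(PK)^{-Cs^2}$.

Apply Claim~\ref{cl:A} to $h=b+(a+y)$ and then to $b=\sum_lb^l$. Outside an event of probability $2\epsilon$, whenever $\xi$ is defined we have
\begin{equation}\label{eq:dec}
\xi\approx\xi_b+\rho,\qquad\xi_b\approx\sum_{c\text{ small}}\xi_c.
\end{equation}
Here $\xi_c$ is taken from a spectral list $U_c$ in $c$, for each piece $c$. For fixed $(a,y)$, the term $\rho$ is taken from a degenerate list in $b$. We choose $\xi_b$ and $\rho$ as functions of $(a,y,b)$.

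\medskip\noindent\emph{The label determines $\xi_c$.} Fix a piece $c$. Let $w$ consist of $y$ and, if $c$ is small, the variables $b_i^l$ not in $c$. Let $G_c$ be the event that there is a label and that the first relation in \eqref{eq:dec} holds, together with the second if $c$ is small. Both $G_c$ and $\xi_c$ are determined by $(a,c,w)$. On $G_c$, the difference $\xi-\xi_c$ has lower order in $c$.

Let $w'$ be an independent copy of $w$, and use primes for values at $(a,c,w')$. Suppose that $G_c$ holds at both points, with the same label. Then $\xi-\xi'$ has lower order in $a$. By Claim~\ref{cl:C}, outside a small event it has lower order in $c$, and hence so does $\xi_c-\xi_c'$. Applying Claim~\ref{cl:B} to $U_c-U_c$, we find that $\xi_c-\xi_c'$ is $\approx$ a member of a degenerate list $U_c^*$ in $c$. We arrange that the exceptional events have total probability at most $\epsilon^2/K$.

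Define $\psi_{\lambda,c}(a,c)$ to be $\xi_c'$, where $w'$ is drawn conditionally on $G_c$ holding with label $\lambda$, and set it to $0$ if this is impossible. Consider the event that $G_c$ holds, with label $\lambda$ say, but $\xi_c-\psi_{\lambda,c}$ is not $\approx$ a member of $U_c^*$. The triples $(a,c,\lambda)$ for which the conditioning event has probability below $\epsilon/K$ contribute at most $\epsilon$ to its probability. The others contribute at most $(K/\epsilon)(\epsilon^2/K)=\epsilon$. Fix functions $\psi_{\lambda,c}$ for which the total is at most $2\epsilon$.

It follows that, outside an event of probability $2^{O(s^2)}\epsilon$, if the label is $\lambda$, then
\begin{align}
\xi-\psi_{\lambda,b}&\approx\rho+u_b^*,\label{eq:one}\\
\psi_{\lambda,b}-\sum_{c\text{ small}}\psi_{\lambda,c}&\approx-u_b^*+\sum_{c\text{ small}}u_c^*\label{eq:two}
\end{align}
for some $u_c^*\in U_c^*$.

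Let $B_\lambda$ be the event that \eqref{eq:two} holds for no choice of the $u_c^*$. This event does not involve $y$, and we claim that it is almost independent of the label. Indeed, $y+b$ is a sum of at least $L^{1/2}$ independent copies of $b$, one of them $b$ itself, and an independent remainder. The centered conditional expectations of a function of $y+b$ on these copies are orthogonal and have equal norms. So, for fixed $a$, the probability of label $\lambda$ given $b^0,\dots,b^{s+1}$ has variance at most $L^{-1/2}$. Therefore
\[
\PP(\text{label }\lambda\text{ and }B_\lambda\mid a)\ge\PP(\text{label }\lambda\mid a)\,\PP(B_\lambda\mid a)-L^{-1/4}.
\]
Call $\lambda$ \emph{reliable} for $a$ if $\PP(B_\lambda\mid a)\le\sqrt\epsilon$. Summing over $\lambda$ shows that an unreliable label occurs with probability at most $2^{O(s^2)}\sqrt\epsilon$.

\medskip\noindent\emph{Removing the degenerate terms.} We now consider all the maps together and condition on all the $a_j$ and $y_j$. Probabilities below include the average over these variables. Apply the induction hypothesis to the variables $b_j^l$ and an extra variable $t\sim L_1$, and to the constituents of all the degenerate lists in \eqref{eq:one} and \eqref{eq:two}. We use a moderate parameter $P'\ge1/\epsilon$. This gives a refinement $\F_1$ to scale $L_2=L_1^{1/M'}$, where $M'$ is the exponent for $s-1$ and $P'$.

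We must also control the errors hidden by the sign $\approx$. Each is a function $\zeta$ of the $b_j^l$ with $|\zeta|\le\Lambda^{-1/3}$, where we set $\zeta=0$ if the relation fails. By \eqref{eq:char}, $\E|e(\zeta\cdot t)-1|\le1/L_2$, so this expectation is at most $3/L_2$ at the random point of $\F_1$. Averaging over $t$ first and using \eqref{eq:char} again, we get $|\F_1^*\zeta|\le L_2^{-1/2}$ with probability at least $1-5/L_2$. Hence, outside an event of probability $O(\epsilon)$, whenever \eqref{eq:one} or \eqref{eq:two} holds, we have, respectively,
\begin{equation}\label{eq:small}
|\F_1^*(\xi-\psi_{\lambda,b})|\le L_2^{-1/3}\qquad\text{or}\qquad\Big|\F_1^*\Big(\psi_{\lambda,b}-\sum_{c\text{ small}}\psi_{\lambda,c}\Big)\Big|\le L_2^{-1/3}.
\end{equation}

\medskip\noindent\emph{Removing the main terms.} Put $L_3=L_2^{1/10}$, discard $t$ and restrict $\F_1$ to scale $L_3/(s+2)$. Let $z^l$ be the coordinates of $(b_j^l)_j$ in this frame. Then $(x_j)_j$ is determined by $z=\sum_lz^l$, which has scale $L_3$. Take new configurations $\tau^l\sim L_3/(s+2)$ on the set of blocks and let $\tau=\sum_{l=0}^{s+1}\tau^l$. Define
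\[
\phi(z,\tau)=\big(\F_1^*\psi_{\lambda,b}\cdot\tau\big),
\]
with one coordinate for each map and each of its reliable labels, so at most $PK$ in all.

By reliability, \eqref{eq:small} and \eqref{eq:char}, outside an event of probability $O(PK\sqrt\epsilon)$ every coordinate of $\phi$ is within $2^{-s-2}/L_3$ of
\[
\sum_{c\text{ small}}\ \sum_{l=0}^{s+1}\F_1^*\psi_{\lambda,c}\cdot\tau^l.
\]
Each term here involves at most $s+1$ of the $s+2$ pairs $(z^l,\tau^l)$, so it cancels in the test \eqref{eq:test} with $d=s+1$. Thus $\phi$ is an $(s+1,\epsilon')$-polynomial at scale $L_3$, where $\epsilon'$ has mean $O(2^sPK\sqrt\epsilon)$. Lemma~\ref{lem:poly} gives a refinement $\F_2$ of $(z,\tau)$ to scale $\ell$, together with constants $\theta_{\F_2}$.

Now use the first bound in \eqref{eq:small}. Outside an event of probability
\[
1/(100P)+2^{O(s^2)}PK\sqrt\epsilon\le1/(10P),
\]
each value $\xi$ defined at the random point has a reliable label, and $\F_1^*\xi\cdot\tau$ is within $2/\ell$ of the corresponding coordinate of $\theta_{\F_2}$. Neither $\xi$ nor its label depends on $\tau$. By Markov's inequality, with probability at least $1-1/P$ the conditional probability of failure over $\tau$ is at most $1/10$. In that case, each $e(\F_1^*\xi\cdot\tau)$ has conditional mean of modulus above $1/e$, so $|\F_2^*\F_1^*\xi|\le\ell^{-1/2}$ by \eqref{eq:char}.

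Discarding $\tau$, composing the frames and adding $a_j+y_j$ to the bases gives the required refinement. Its exponent satisfies $\log M\le\log M'+P^{2^{O(s^2)}}$. Since $P'$ is moderate, the stated bound on $M$ follows.
\end{proof}

\section{Proof of the local inverse theorem}\label{sec:inverse}

\begin{proof}[Proof of Theorem~\ref{thm:inv}]
For $s=1$, take the trivial refinement. For $s\ge2$, we pass to a refinement on which the cut norm of order $s-1$ is large.

Put $\Lambda=\lfloor L^{1/50}\rfloor$ and $L_1=\Lambda^{1/20}$. Split off a part $h_i\sim L_1$ from $u_i$ for $i\le s-2$ and a part $t\sim\Lambda$ from $u_{s-1}$. Let $\beta$ be the sum of the remainders and let $x=u_s$. Fixing the remainders and applying the box inequality gives
\[
\E_{\beta,h^0,h^1,x'}\,\E_x|\E_tg(x+t)g(x'+t)|^2\ge\epsilon^{2^s},\quad\text{where}\quad g(v)=\prod_{\omega\in\{0,1\}^{s-2}}f\Big(\beta+v+\sum_ih_i^{\omega_i}\Big).
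\]
Let $\gamma=\epsilon^{2^s}/400$. By Lemma~\ref{lem:char}, with probability at least $\gamma$ the function $g(x'+\cdot)$ has correlation at least $\gamma$ with some character $\xi$. For fixed $(\beta,h^0,x')$, this defines a spectral map of $h=h^1$. There is therefore a weight $|w|\le1$, not depending on $t$ and supported where $\xi$ is defined, with
\[
\E\,w\,e(-\xi(h)\cdot t)\,g(x'+t)\ge\gamma^2.
\]

Write $t=t_0+t_1$ with $t_1\sim L_1$. For fixed $(\beta,h^0,x',t_0)$, apply Lemma~\ref{lem:key} to the variables $h_1,\dots,h_{s-2},t_1$ with $P=10/\gamma^2$. This gives a refinement to a scale $L_2$, which we restrict to $L_3=L_2^{1/4}$. In the factor $e(-\xi(h)\cdot t)$, replace $t_1$ by its base. By \eqref{eq:char}, these steps change the expectation by at most $2/L_2+2/P+2\pi|\Gamma|L_2^{-1/4}\le\gamma^2/2$.

What remains is $f(\beta+x'+t+\sum_ih_i)$ times factors which each omit one of $h_1,\dots,h_{s-2},t_1$. The argument of $f$ originally had scale $L$. Adding the components, we thus obtain a refinement $\F$ of a configuration of scale $L$ with
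\[
\E_\F\|f\circ\F\|_{s-1,(s-1)L_3}\ge\gamma^2/2.
\]
With probability at least $\epsilon'=\gamma^2/4$, this norm is at least $\epsilon'$. Apply induction on those frames and restrict the others. Since $\epsilon'=\epsilon^{O(2^s)}$, the final bias is at least $\epsilon^{2^{O(s^2)}}$. Every parameter $P$ used is at most $\epsilon^{-2^{O(s^2)}}$, which gives the bound on $M$.
\end{proof}

\section{Proof of the upper bound for $U(k,r)$}

We use a nested density increment on the sum of the densities of the colors. In the integers, this strategy is due to Sanders~\cite{Sa}, building on work of Shkredov and of Chapman and Prendiville~\cite{CP}.

Take $|\Gamma|=1$, so that configurations are multisets in $[n]$. The \emph{density} of a color class $A$ on a frame is the probability that a random point is a set belonging to $A$. Let $\epsilon=(8r)^{-2^k}$, and let $\delta$ and $M$ be given by Theorem~\ref{thm:inv} for $s=k$. They also work for smaller $s$. Put
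\[
\kappa=2^{-k-4}\delta,\qquad\ell_0=\lceil3/\kappa\rceil,\qquad\ell_{u+1}=\ell_u^{32M}.
\]

A \emph{system} $\D$ is a family of disjoint non-empty blocks, and $\langle\D\rangle$ is the family of their unions, including the empty set. The \emph{robust density} $\alpha_A(\D)$ is the largest $\alpha$ for which some random set $\beta$, disjoint from all the blocks, satisfies $\PP(\beta\cup Y\in A)\ge\alpha$ for every $Y\in\langle\D\rangle$. It does not decrease when $\D$ is replaced by a system contained in $\langle\D\rangle$.

\begin{lem}\label{lem:robust}
Let $m\ge\ell_0$ be an integer. If $A$ has density $\alpha$ on a frame $\F$ of scale $\ell\ge m^4$, then some $m$ of its blocks form a system $\D$ with $\alpha_A(\D)\ge\alpha-\kappa$.
\end{lem}

\begin{proof}
Assume that $\alpha>\kappa$. If a proportion $\theta$ of the blocks meet the base, then $\alpha\le e^{-\theta\ell}$, so $m\theta\le1/m$. Apply \eqref{eq:all} to the complement of $\F^{-1}(A)$. We find a set $J$ of $m$ blocks, none meeting the base, such that $\PP(\F(z+Y)\in A)\ge\alpha-2/m$ for all $Y\subseteq J$. The probability that $z$ meets $J$ is at most $1/m$. Take $\beta=\F(z)$ if this is a set and $z$ misses $J$, and take $\beta=\emptyset$ otherwise.
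\end{proof}

\begin{lem}\label{lem:chain}
Let $1\le j\le k$, $T_j=(2r/\kappa)^{j-1}$, $t\ge T_j$ and $n\ge\ell_t^8$. For every $r$-coloring of the non-empty subsets of $[n]$, there are a color class $A$, an integer $u\ge t-T_j+1$, disjoint sets $\beta_1,\dots,\beta_j$ and a system $\mathcal B$ of $\ell_u^8$ blocks disjoint from them with the following property. For non-empty $I\subseteq[j]$, let $\F_I$ be the frame with base $\bigcup_{i\in I}\beta_i$, blocks $\mathcal B$ and scale $|I|\ell_u$, and let $\alpha_I$ be the density of $A$ on it. Then
\[
\alpha_{\{1\}}\ge\frac1{2r},\qquad\alpha_I\ge\frac1{4r},\qquad\|1_A\circ\F_I-\alpha_I\|_{|I|,|I|\ell_u}<\epsilon.
\]
\end{lem}

\begin{proof}
For $j=1$, take $u=t$, $\beta_1=\emptyset$ and singleton blocks. A random point is a non-empty set with probability at least $1/2$, so the densest color works.

For $j\ge2$, we maintain a system $\D$ of $\ell_v^8$ blocks, starting with singletons and $v=t$. Apply the case $j-1$ inside $\langle\D\rangle$ to obtain $A$, $u$, $\beta_1,\dots,\beta_{j-1}$ and $\mathcal B$. Put $\alpha^*=\alpha_A(\D)+2\kappa$. Suppose that $A$ has density above $\alpha^*$ on some frame with blocks in $\langle\D\rangle$, an arbitrary base and scale at least $\ell_{u-1}^{32}$. Then use Lemma~\ref{lem:robust} to replace $\D$ by a system of $\ell_{u-1}^8$ blocks and start again. Each restart increases the sum of the $r$ robust densities by more than $\kappa$ and lowers $v$ by at most $T_{j-1}$. So the process stops after at most $r/\kappa$ restarts, with $u\ge t-T_j+1$.

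At that point, $\alpha^*\ge\alpha_{\{1\}}\ge1/(2r)$. Draw $\beta_j$ from the distribution defining $\alpha_A(\D)$, and let $I\ni j$. A random point of $\F_I$ has the form $\beta_j+Y$, where $Y$ is independent of $\beta_j$ and lies in $\langle\D\rangle$ with probability at least $1-\kappa$. Hence $\E\alpha_I\ge\alpha^*-3\kappa$, while $\alpha_I\le\alpha^*$ always. We can therefore fix $\beta_j$ so that, for all $I\ni j$,
\[
\alpha_I\ge\alpha^*-3\cdot2^{j-1}\kappa\ge\alpha^*-\delta/8\ge1/(4r).
\]
If one of the cut norms were at least $\epsilon$, Theorem~\ref{thm:inv} would give a refinement to scale $\ell_{u-1}^{32}$ whose densities deviate from $\alpha_I$ by at least $\delta$ on average. Their mean is within $\kappa$ of $\alpha_I$. One of them would then be at least $\alpha_I+(\delta-\kappa)/2>\alpha^*$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:chain} with $j=k$, $t=\lceil T_k\rceil$ and $n=\ell_t^8$. Note that $\log\log n\le r^{2^{O(k^3)}}$. Take $z_1,\dots,z_k\sim\ell_u$ and let $S_i=\F_{\{i\}}(z_i)$, so that $\sum_{i\in I}S_i=\F_I(\sum_{i\in I}z_i)$. In the expectation
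\[
\E\prod_{\emptyset\ne I\subseteq[k]}1_A\Big(\sum_{i\in I}S_i\Big),
\]
replace the factors by their means in decreasing order of $|I|$. When $I$ is reached, every other remaining factor omits some $z_i$ with $i\in I$, so the error is at most $\epsilon$. The expectation is therefore at least $(4r)^{-2^k}-2^k\epsilon>0$. Thus, for some outcome, all these sums lie in $A$. Since $A$ consists of non-empty sets, the $S_i$ are then non-empty and disjoint.
\end{proof}

\section{Proof of the bound for restricted progressions}

\begin{proof}[Proof of Theorem~\ref{thm:ap}]
Let $\epsilon=(\alpha/p)^{(k+2)2^k}$, and let $\delta$ and $M$ be given by Theorem~\ref{thm:inv} for $s=k-1$. Suppose that $A\subseteq\mathbb F_p^n$ has density $\alpha'\ge\alpha$ and contains no progression of the required form, and that $n\ge m^{20M}$ with $m\ge6/(\epsilon\delta)$. We find a subset of $\mathbb F_p^m$ with no such progression and density at least $\alpha'+\epsilon\delta/4$. This cannot happen more than $4/(\epsilon\delta)$ times, which gives the theorem.

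Put $L=n^{1/4}$ and $f=1_A-\alpha'$. Let $x\in\mathbb F_p^n$ be uniform. Let $d$ be the sum of $k-1$ independent vectors whose coordinates are independent Poisson variables with mean $L/n$, reduced modulo $p$. Then $d\in\{0,1\}^n\setminus\{0\}$ with probability at least $1-\alpha^k/2$. By telescoping, there are $j_0\in\{0,\dots,k-1\}$ and functions $|g_j|\le1$ with
\[
\Big|\E f(x+j_0d)\prod_{j\ne j_0}g_j(x+jd)\Big|\ge\frac{\alpha^k}{2k}.
\]
Index the summands of $d$ as $d_j$ for $j\ne j_0$, and replace $x$ by $x-\sum_jjd_j$. The factor $g_j$ no longer depends on $d_j$. With $v_j=(j_0-j)d_j$, the box inequality gives
\begin{equation}\label{eq:box}
\E\prod_{\omega\in\{0,1\}^{k-1}}f\Big(x+\sum_{j\ne j_0}v_j^{\omega_j}\Big)\ge2\epsilon.
\end{equation}

Take $\Gamma=\mathbb F_p$ and let $\iota$ be the additive map sending the atom $(i,\sigma)$ to $\sigma e_i$, where $e_i$ is the $i$th basis vector. As a function of the distribution $\mu$ of one $v_j$, the left-hand side of \eqref{eq:box} has the form $\sum_\theta a_\theta|\hat\mu(\theta)|^2$ with $a_\theta\ge0$. If $\theta$ has $w$ non-zero coordinates, then $|\hat\mu(\theta)|\le\exp(-8Lw/(p^2n))$. For $u\sim L/p^3$, the corresponding coefficient of $\iota(u)$ is $\exp(-Lw/(p^2n))$, which is at least as large. So \eqref{eq:box} remains true when every $v_j$ is distributed as $\iota(u)$.

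It follows that $\|f(x+\iota(\cdot))\|_{k-1,(k-1)L/p^3}\ge\epsilon$ for at least an $\epsilon$-proportion of $x$. Apply Theorem~\ref{thm:inv} with $\ell=m^4$ for these $x$, and take the trivial refinement for the others. The means of $f$ on the resulting frames have average at least $-1/\ell$ and average absolute value at least $\epsilon\delta$. One of them is therefore at least $(\epsilon\delta-1/\ell)/2$.

Apply Lemma~\ref{lem:shift} in that frame, with $Y$ assigning an independent uniform letter to each element of $J$. We obtain $x'\in\mathbb F_p^n$ and disjoint non-empty blocks $B_1,\dots,B_m$ such that $x'+\sum_iy_i1_{B_i}\in A$ for at least an $(\alpha'+\epsilon\delta/4)$-proportion of $y\in\mathbb F_p^m$. A progression of the required form among these $y$ would give one in $A$, so this is the set we wanted.
\end{proof}

\section{Concluding remarks}

We now know that $U(k,2)$ lies between a double exponential and a quadruple exponential in a power of $k$. We have not been able to close this gap, but we expect the lower bound to be closer to the truth.

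\begin{conj}
There is an absolute constant $C$ such that $U(k,2)\le2^{2^{k^C}}$ for all $k\ge2$.
\end{conj}

Each density increment in our proof replaces the number of blocks by a small power of itself, so the conjecture would need either far fewer increments or much cheaper ones.

One may also ask for $\max S_i<\min S_{i+1}$ for all $i$, as in the finite form of Hindman's theorem. Our argument does not give this, since the blocks built in Lemma~\ref{lem:ramsey} and the sets chosen in the final count are interleaved. It would be interesting to know whether a tower of bounded height suffices for that version too.

\end{document}
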